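\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[shortlabels]{enumitem}

\renewcommand{\emptyset}{\varnothing}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\BB}{\mathbb B}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}
\newcommand{\Prep}{\mathbb S}
\newcommand{\D}{\mathcal D}
\newcommand{\R}{\mathcal R}
\newcommand{\rs}{\mathord{\upharpoonright}}
\newcommand{\cat}{{}^\frown}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\Lim}{Lim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
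\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Inaccessible J\'onsson cardinals and Aronszajn trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a strongly inaccessible J\'onsson cardinal need not be weakly compact. Every Ramsey cardinal $\kappa$ has a forcing extension in which it is strongly inaccessible and Rowbottom, and yet carries a $\kappa$-Aronszajn tree. It follows, from the optimal large cardinal hypothesis, that the least J\'onsson cardinal can be strongly inaccessible without being weakly compact. The homogeneous sets are added by an iteration of length $\kappa^+$. To continue the iteration at a stage $\xi<\kappa^+$, we restrict it to cardinals below $\kappa$ along the $\xi^{th}$ canonical reflection function, and we assemble names for the restricted iterations into names at $\kappa$.
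\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{section_introduction}

Many large cardinals are defined by asking that every coloring be constant on a large set. If one only asks that some color be omitted, it is much less clear what remains of the large cardinal. A cardinal $\kappa$ is \emph{Ramsey} if for every $c:[\kappa]^{<\omega}\to2$ there is an $X\in[\kappa]^\kappa$ such that $c$ is constant on each $[X]^n$. It is \emph{J\'onsson} if for every $c:[\kappa]^{<\omega}\to\kappa$ there is an $X\in[\kappa]^\kappa$ with $c"[X]^{<\omega}\neq\kappa$. Between the two, a cardinal $\kappa>\omega_1$ is \emph{Rowbottom} if for all $\lambda<\kappa$ and $c:[\kappa]^{<\omega}\to\lambda$ there is an $X\in[\kappa]^\kappa$ such that $c"[X]^{<\omega}$ is countable (see \cite[Sections 7 and 8]{Kanamori}). Ramsey cardinals are weakly compact. A regular J\'onsson cardinal may fail to be weakly compact simply because it is not a strong limit, as happens when the continuum is real-valued measurable. This article concerns the remaining case: must a \emph{strongly inaccessible} J\'onsson cardinal be weakly compact? The question is listed as open by Benhamou and Zhang \cite[Section 1]{BenhamouZhang}, and Garti and Shelah \cite{GartiShelah} record it for the first strongly inaccessible J\'onsson cardinal. From now on, inaccessible means strongly inaccessible.

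Several results point toward a positive answer. Kunen \cite{Kunen70} showed that J\'onsson cardinals are Ramsey in $L[U]$, and Mitchell \cite{Mitchell} showed that every J\'onsson cardinal is Ramsey in the core model. By a theorem of Tryba \cite{Tryba} and Woodin, every stationary subset of a regular J\'onsson cardinal reflects. Shelah \cite{Shelah413} proved that an inaccessible J\'onsson cardinal $\kappa$ is $\kappa\times\omega$-Mahlo, and by work of Rinot \cite{Rinot}, $\square(\kappa)$ fails at such a cardinal. In the other direction, there are models in which an inaccessible cardinal is not weakly compact but carries a $\kappa$-saturated ideal (Kunen \cite{Kunen78}), satisfies the Halpern--L\"auchli theorem (Zhang \cite{Zhang}), or has all finite degrees of higher stationary reflection (Benhamou and Zhang \cite{BenhamouZhang}). Kunen's method cannot be applied directly to our question, since it adds a $\kappa$-Suslin tree, and such a tree yields $\kappa\not\to[\kappa]^2_\kappa$.

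We show that the answer is negative.

\begin{theorem}\label{theorem_main}
There is a sequence $\la N_n:n<\omega\ra$ of natural numbers such that, whenever $\kappa$ is a Ramsey cardinal, the following hold in some set forcing extension.
\begin{enumerate}
\item $\kappa$ is inaccessible and there is a $\kappa$-Aronszajn tree.
\item For all $\lambda<\kappa$ and $c:[\kappa]^{<\omega}\to\lambda$ there is an $X\in[\kappa]^\kappa$ such that $|c"[X]^n|\leq N_n$ for all $n<\omega$.
\end{enumerate}
In particular, $\kappa$ is Rowbottom and J\'onsson but not weakly compact.
\end{theorem}

The cardinal in Theorem \ref{theorem_main} also satisfies $\kappa\to[\kappa]^n_\omega$ for every $n$. Because the theorem needs nothing beyond a Ramsey cardinal, it settles the question about the first such cardinal as well, with the exact consistency strength.

\begin{theorem}\label{theorem_least}
The following are equiconsistent over {\rm ZFC}.
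\begin{enumerate}
\item There is a Ramsey cardinal.
\item There is a J\'onsson cardinal, and the least one is inaccessible and Rowbottom but not weakly compact.
\end{enumerate}
\end{theorem}

One step of the proof resembles a construction in Cody's work on higher indescribability \cite{Cody}, whose notation we use. An object of length $\xi$, where $\kappa\leq\xi<\kappa^+$, is too long to be reflected below $\kappa$ as it stands, but it has a restriction to $\beta<\kappa$ in which only the indices from the following set are kept.

\begin{definition}[see \cite{Cody}]\label{definition_reflection}
For $\kappa\leq\xi<\kappa^+$ fix a bijection $b_{\kappa,\xi}:\kappa\to\xi$. The $\xi^{th}$ \emph{canonical reflection function} is given by $F^\kappa_\xi(\beta)=b_{\kappa,\xi}[\beta]$ for $\beta<\kappa$.
\end{definition}

Cody restricts infinitary formulas in this way, and a formula can be recovered from its restrictions because they represent it in normal generic ultrapowers \cite{Cody,CodyHoly}. Here the long object is a forcing iteration of length $\xi$. We force with its restriction at stage $\beta$ of a preparation, and we recover a name at $\kappa$ from a coherent family of names for the restrictions. Indiscernibles take the place of the ultrapower.

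In Section \ref{section_iteration} we describe a class of iterations in which each stage adds a $\kappa$-tree together with a subset of $\kappa$. Finite tuples of nodes of the new tree are labelled by approximations to branches through the earlier trees. As in \cite{Kunen78}, the iteration followed by the forcing that adds these branches is equivalent to a $\kappa$-closed forcing. The use of trees that map to earlier trees recalls Jensen's iteration for the Suslin hypothesis \cite{DevlinJohnsbraten}. We prove that the first tree stays Aronszajn in every such iteration. For this it is essential that the empty tuple has no label.

In Section \ref{section_preparation} we define the preparation, which is a variant of Woodin's fast function forcing and Hamkins' lottery preparation \cite{Hamkins}, and we collect what we need about indiscernibles. In Section \ref{section_restriction} we restrict the iteration and prove that suitably definable names have limits. The device of adding many generic branches and passing to an indiscernible $\Delta$-system of coordinates comes from Harrington's forcing proof of the Halpern--L\"auchli theorem. It was adapted to measurable cardinals by Shelah \cite{Shelah288} and developed in \cite{DLM,DobrinenHathaway,Zhang}, where conditions are also attached to tuples of nodes. The root of the $\Delta$-system would be a label for the empty tuple, so in Corollary \ref{corollary_limits} we give each node its own copy of the root. Finally, in Section \ref{section_consistency}, we use the limits to predict the colors that can appear on the generic set, and we prove Theorems \ref{theorem_main} and \ref{theorem_least}.

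Our conventions are as follows. Stronger conditions are smaller. A poset is \emph{$\kappa$-closed} if descending sequences of length less than $\kappa$ have lower bounds, and it is \emph{$\kappa$-distributive} if it adds no sequences of ordinals of length less than $\kappa$. The length of a sequence $y$ is $|y|$. For a set $A$, we write $K(A)$ for the set of \emph{nonempty} finite sequences from $A$, with repetitions allowed. We let $\Omega=\omega\times\kappa$, and $\Omega_j=j\times\kappa$ for $1\leq j<\omega$.

\section{Iterations of labelled trees}\label{section_iteration}

Throughout this section $\kappa$ is inaccessible.

\subsection{Rules and exact conditions}

A \emph{stump of height $\delta<\kappa$} is a nonempty set $t\subseteq{}^{\leq\delta}2$, closed under initial segments, in which every node extends to a node of length $\delta$, and which contains $y\cat0$ and $y\cat1$ whenever $y\in t$ and $|y|<\delta$. We write $t_\gamma$ for the set of nodes of length $\gamma$, and call the members of $t_\delta$ \emph{top nodes}. A \emph{splitting tree} is a set $T\subseteq{}^{<\kappa}2$ such that $T\cap{}^{\leq\delta}2$ is a stump of height $\delta$ for every $\delta<\kappa$. If $k$ is a finite sequence of nodes, then $k\rs\gamma$ is obtained by restricting each entry to $\gamma$.

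Suppose $\vec T=\la T^\eta:\eta<\xi\ra$ is a sequence of splitting trees and $Z$ is a nonempty set. A \emph{coordinate} is a triple $(\eta,y,z)$ with $\eta<\xi$, $y\in T^\eta$ and $z\in Z$. We call $z$ its \emph{copy}. The poset $\BB(Z)$ consists of the functions $r$, defined on fewer than $\kappa$ coordinates, such that $y\subseteq r(\eta,y,z)\in T^\eta$. We let $r'\leq r$ if $\dom r\subseteq\dom r'$ and $r(v)\subseteq r'(v)$ for all $v\in\dom r$. A generic filter is identified with the function $g$ that assigns to $(\eta,y,z)$ the resulting cofinal branch of $T^\eta$ through $y$.

\begin{definition}\label{definition_labelled}
A \emph{labelled stump over $\vec T$} of height $\delta$ is a triple $(t,\ell,x)$ such that
\begin{enumerate}
\item $t$ is a stump of height $\delta$,
\item $\ell:\bigcup_{\gamma\leq\delta}K(t_\gamma)\to\BB(\Omega)$, and $\ell(k)\leq\ell(k\rs\gamma')$ for $k\in K(t_\gamma)$ and $\gamma'\leq\gamma$,
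\item $x:\delta\to\kappa$ is strictly increasing.
\end{enumerate}
The \emph{top labels} are the $\ell(k)$ with $k\in K(t_\delta)$. Restrictions to smaller heights and end extensions are defined in the obvious way. The labelled stump is \emph{separated} if, whenever $\gamma<\delta$ and $k,k'\in K(t_{\gamma+1})$ are distinct with $k\rs\gamma=k'\rs\gamma$, the nodes $\ell(k)(v)$ and $\ell(k')(v)$ are incomparable for every $v\in\dom\ell(k\rs\gamma)$.
\end{definition}

\begin{definition}\label{definition_rule}
A \emph{rule over $\vec T$} is a set $\R$ of labelled stumps over $\vec T$ with the following properties.
\begin{enumerate}[(R1)]
\item $\R$ is nonempty and closed under restrictions.
\item Every member of height $\delta$ has an end extension in $\R$ of height $\delta+1$.
\item $\R$ is closed under strengthening top labels.
\item A labelled stump of limit height is in $\R$ if all its proper restrictions are.
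\end{enumerate}
The poset $\QQ(\R)$ consists of the separated members of $\R$, ordered by end extension, together with a trivial largest condition.
\end{definition}

The set of all labelled stumps is a rule, which we call \emph{trivial}. For any rule, every nontrivial condition of $\QQ(\R)$ can be lengthened by one level. To see this, apply (R2). Only finitely many new tuples $k$ have a given restriction $k\rs\delta$. For each $v\in\dom\ell(k\rs\delta)$, extend the corresponding nodes $\ell(k)(v)$ to a common length, and then append distinct finite strings of equal length. The result is separated, and it is in $\R$ by (R3).

A \emph{rule iteration} of length $\xi\leq\kappa^+$ is an iteration $\PP_\xi$ with supports of size less than $\kappa$ in which each iterand $\dot\QQ_\eta$ is forced to be $\QQ(\dot\R_\eta)$ for a rule $\dot\R_\eta$ over $\la T^\zeta:\zeta<\eta\ra$. Here $T^\zeta$ is the union of the stumps in the generic filter at stage $\zeta$. Lemma \ref{lemma_density} will show inductively that these are splitting trees, so that the definition makes sense at every stage.

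\begin{definition}\label{definition_exact}
A condition $p\in\PP_\xi$ is \emph{exact} if for each $\eta\in\supp p$,
\begin{enumerate}
\item $p(\eta)$ is the check name of a triple $(t,\ell,x)$, with which we identify it, and
\item if $(\zeta,y,z)$ is in the domain of a top label of $p(\eta)$, then $\zeta\in\supp p$ and the value of that label at $(\zeta,y,z)$ is a top node of $p(\zeta)$.
\end{enumerate}
For $Z\neq\emptyset$, let $\EE_\xi(Z)$ be the set of \emph{exact pairs} $(p,r)$, where $p$ is exact and $r$ is a function of size less than $\kappa$ such that
\begin{enumerate}[resume]
\item $\dom r$ consists of triples $(\eta,y,z)$ with $\eta\in\supp p$, $y$ a node of $p(\eta)$ and $z\in Z$, and every such pair $(\eta,y)$ occurs with at least one $z$,
\item $r(\eta,y,z)$ is a top node of $p(\eta)$ extending $y$.
\end{enumerate}
Exact pairs are ordered by coordinatewise end extension of $p$ and by extension of $r$ as in $\BB(Z)$.
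\end{definition}

\begin{remark}\label{remark_exact}
Since every node of a stump extends to a top node, we have the following.
\begin{enumerate}
\item If $(p,r)\in\EE_\xi(Z)$ and $p'\leq p$ is exact, then $(p',r')\leq(p,r)$ in $\EE_\xi(Z)$ for some $r'$.
\item If $\emptyset\neq Y\subseteq Z$, then $\EE_\xi(Y)$ is a complete suborder of $\EE_\xi(Z)$. Indeed, a reduction of $(p,r)$ is obtained by keeping $p$, discarding the coordinates with copies outside $Y$, and adding coordinates to restore Definition \ref{definition_exact}(3). The same operation shows that incompatibility is preserved. Hence a generic filter can be pulled back along any injection of sets of copies.
\end{enumerate}
\end{remark}

\begin{lemma}\label{lemma_closure}
Every directed set $D\subseteq\EE_\xi(Z)$ of size less than $\kappa$ has a lower bound $(p^*,r^*)$ in $\EE_\xi(Z)$, in which $r^*$ uses only copies that are used in $D$.
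\end{lemma}

\begin{proof}
Let $\supp p^*$ be the union of the supports occurring in $D$. For $\eta$ in this set, the $p(\eta)$ with $(p,r)\in D$ and $\eta\in\supp p$ form a chain under end extension. If the chain has a longest member, let $p^*(\eta)$ be that member. Otherwise take the union of the chain, add all its cofinal branches as top nodes, and label each tuple $k$ of top nodes by the pointwise union of the labels of its proper restrictions. These objects have size less than $\kappa$ because $\kappa$ is inaccessible. Let $r^*$ be the pointwise union of the second components of members of $D$.

By directedness, $r^*(\eta,y,z)$ is the union of top nodes of $p(\eta)$ for all sufficiently strong $(p,r)\in D$. So it is a top node of $p^*(\eta)$. In particular, by Definition \ref{definition_exact}(3), every node of $p^*(\eta)$ extends to a top node. Similarly, suppose $k$ is a tuple of top nodes of $p^*(\eta)$ and $v=(\zeta,y,z)\in\dom\ell(k)$. For all sufficiently strong $(p,r)\in D$, the node $\ell(k\rs\hgt p(\eta))(v)$ is a top node of $p(\zeta)$. Hence $\ell(k)(v)$ is a top node of $p^*(\zeta)$.

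It follows by induction on $\eta$ that $p^*\rs\eta$ is a condition below every $p\rs\eta$ from $D$, and that it forces the labels of $p^*(\eta)$ to lie in $\BB(\Omega)$. By (R1) and (R4) it then forces $p^*(\eta)\in\dot\QQ_\eta$; separation only concerns successor levels. Thus $p^*$ is exact. To finish, for each new top node $y$ of $p^*(\eta)$ put $r^*(\eta,y,z)=y$, where $z$ is a copy already in use.
\end{proof}

\begin{lemma}\label{lemma_density}
Suppose $\PP_\xi$ is a rule iteration.
\begin{enumerate}
\item The exact conditions are dense in $\PP_\xi$.
\item $\PP_\xi$ is $\kappa$-distributive.
\item For $\eta<\xi$ and $\gamma<\kappa$, the exact $p$ with $\hgt p(\eta)\geq\gamma$ are dense. So $T^\eta$ is forced to be a splitting tree.
\item $\EE_\xi(Z)$ is dense in $\PP_\xi*\dot\BB(Z)$. So $\BB(Z)$ is forced to be $\kappa$-distributive.
\item $\PP_\xi$ has the $\kappa^+$-chain condition, and if $\xi<\kappa^+$ then there are at most $\kappa$ exact conditions.
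\end{enumerate}
\end{lemma}

\begin{proof}
We proceed by induction on $\xi$. First let us derive the other clauses from (1). By Remark \ref{remark_exact}(1) and Lemma \ref{lemma_closure}, we can build a descending sequence of exact pairs of any length less than $\kappa$, extending the first component as we please at successor steps. This gives (2). It also gives (3), because $p(\eta)$ can be lengthened by one level at each step. For (4), given $(p,\dot r)$, use (2) to decide $\dot r$. Use (2) and (3) to pass to an exact condition whose stumps contain all the nodes mentioned by $r$, and then extend $r$ to obtain an exact pair. For (5), the count follows from $\kappa^{<\kappa}=\kappa$. Among $\kappa^+$ exact conditions, the $\Delta$-system lemma gives two that agree on the intersection of their supports, and their union is a common extension.

Now we prove (1). Suppose $\xi=\eta+1$ and $(p,\dot q)\in\PP_\xi$. We may assume that $\dot q$ is nontrivial. Lengthen $\dot q$ by one level. Since $\PP_\eta$ is $\kappa$-distributive, we may extend $p$ to decide the result, say as $q'$. Extend further to an exact $p'\in\PP_\eta$ whose stumps contain all the nodes mentioned in the labels of $q'$. Strengthen the top labels of $q'$, without changing their domains, so that all their values are top nodes of $p'$. This preserves separation. By (R3) the result is an exact extension of $(p,\dot q)$.

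If $\xi$ is a limit with $\cf\xi\geq\kappa$, then supports are bounded and there is nothing to prove. Otherwise let $\la\xi_\nu:\nu<\cf\xi\ra$ be increasing and cofinal in $\xi$, and let $p\in\PP_\xi$. We construct a descending sequence of pairs $(p_\nu,r_\nu)\in\EE_{\xi_\nu}(Z)$ with $p_\nu\leq p\rs\xi_\nu$. At step $\nu$, take a lower bound of the earlier pairs by Lemma \ref{lemma_closure}, append the remaining part of $p\rs\xi_\nu$ to its first component, and apply the inductive hypothesis and Remark \ref{remark_exact}(1). A lower bound for the whole sequence gives an exact extension of $p$.
\end{proof}

\subsection{Preserving an Aronszajn tree}

In Lemma \ref{lemma_closure} we continued every branch. Next we show that separation allows us to omit one.

\begin{proposition}\label{proposition_aronszajn}
Every rule iteration of nonzero length forces that $\kappa$ is inaccessible and $T^0$ is a $\kappa$-Aronszajn tree.
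\end{proposition}

\begin{proof}
By Lemma \ref{lemma_density}, $\kappa$ remains inaccessible and $T^0$ is a $\kappa$-tree. Suppose that an exact $p_0$, with $0\in\supp p_0$, forces $\dot y\in{}^\kappa2$ to be a branch of $T^0$. Choose a descending sequence of exact conditions $p_n$ and an increasing sequence of strong limit cardinals $\delta_n<\kappa$ such that
\begin{enumerate}[(i)]
\item $\delta_n$ exceeds $|\supp p_n|$, the heights of the $p_n(\eta)$, and the sizes of all labels in $p_n$,
\item $p_{n+1}$ decides $\dot y\rs\delta_n$, and $\hgt p_{n+1}(\eta)\geq\delta_n$ for all $\eta\in\supp p_n$.
\end{enumerate}
Let $\delta=\sup_n\delta_n$ and $S=\bigcup_n\supp p_n$. For $\eta\in S$ let $(t^\eta,\ell^\eta,x^\eta)$ be the union of the $p_n(\eta)$, and let $[t^\eta]\subseteq{}^\delta2$ be the set of cofinal branches of $t^\eta$. The values decided for $\dot y$ have a union $y^*\in[t^0]$. For $k\in K([t^\eta])$ let $\ell^\eta(k)$ be the pointwise union of the $\ell^\eta(k\rs\gamma)$ for $\gamma<\delta$. By exactness, its value at a coordinate with first entry $\zeta$ belongs to $[t^\zeta]$. Say that $(\eta,k)$ \emph{requires} $(\zeta,y)$ if $y$ is such a value.

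We claim that a given $(\zeta,y)$ is required by at most $\delta$ pairs $(\eta,k)$. For each such pair choose $v$ and $\gamma<\delta$ with $\ell^\eta(k)(v)=y$ and $v\in\dom\ell^\eta(k\rs\gamma)$. By (i) there are at most $\delta$ possible triples $(\eta,k\rs\gamma,v)$. Suppose $k\neq k'$ give the same triple. Then there is a $\gamma'\geq\gamma$ such that $k$ and $k'$ have the same restriction to $\gamma'$ but not to $\gamma'+1$. Separation gives $\ell^\eta(k)(v)\neq\ell^\eta(k')(v)$, a contradiction. This proves the claim.

Let $O$ be the smallest set such that $(0,y^*)\in O$ and, whenever $(\eta,k)$ requires a member of $O$, we have $(\eta,y)\in O$ for every entry $y$ of $k$. By the claim, $|O|\leq\delta$.

On the other hand, every node of $t^\eta$ lies on more than $\delta$ cofinal branches. Indeed, a node of length $\delta_n$ has at least $\delta_{n+1}$ extensions of length $\delta_{n+1}$, since one can branch off from a fixed extension at each intermediate level. By K\"onig's theorem, $\prod_{n\geq n_0}\delta_n>\delta$ for all $n_0$.

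Define $p(\eta)$, for $\eta\in S$, by adding to $(t^\eta,\ell^\eta,x^\eta)$ the top nodes $y\in[t^\eta]$ with $(\eta,y)\notin O$, with the labels defined above. Every node extends to a top node, and by the definition of $O$ all values of top labels are top nodes of $p$. As in Lemma \ref{lemma_closure}, $p$ is a condition below every $p_n$. It forces $\dot y\rs\delta=y^*\notin T^0$, a contradiction.
\end{proof}

\section{Preparing a Ramsey cardinal}\label{section_preparation}

\subsection{The preparatory forcing}

The preparation is an Easton support iteration in which the conditions choose the iterands. No bound is placed in advance on the size of the iterand at a given stage.

\begin{definition}\label{definition_preparation}
We define $\Prep_\mu\subseteq V_\mu$ by recursion on inaccessible $\mu$. A condition is a function $s$ such that
\begin{enumerate}
\item $\dom s$ is a set of inaccessibles below $\mu$, and $\dom s\cap\alpha$ is bounded in $\alpha$ for every inaccessible $\alpha\leq\mu$,
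\item $s(\alpha)=(\dot Q_\alpha,\dot q_\alpha)$, where $\dot Q_\alpha\in V_\mu$ is an $\Prep_\alpha$-name for an $\alpha$-closed poset with a largest element $1$, and $\dot q_\alpha$ is an $\Prep_\alpha$-name for an element of $\dot Q_\alpha$,
\item $\dot q_\alpha\in V_\theta$, where $\theta$ is the least inaccessible with $\alpha,\dot Q_\alpha\in V_\theta$, and $\dom s$ is disjoint from the interval $(\alpha,\theta)$.
\end{enumerate}
It follows that $s\rs\alpha\in\Prep_\alpha$ for $\alpha\in\dom s$. We let $s'\leq s$ if $\dom s\subseteq\dom s'$ and, for all $\alpha\in\dom s$, we have $\dot Q'_\alpha=\dot Q_\alpha$ and $s'\rs\alpha\Vdash_{\Prep_\alpha}\dot q'_\alpha\leq\dot q_\alpha$.
\end{definition}

Notice that $\Prep_\beta=\Prep_\mu\cap V_\beta$ for inaccessible $\beta<\mu$. We say that $\beta$ is \emph{active} in a generic $G\subseteq\Prep_\mu$ if it is in the domain of a member of $G$.

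Suppose $\mu$ is an inaccessible limit of inaccessibles and $\dot E$ is an $\Prep_\mu$-name for a $\mu$-closed poset, possibly trivial. Fix an inaccessible $\beta<\mu$ and a possible iterand $\dot Q$ at $\beta$. Let $\LL=\Prep_\beta*\dot Q$, and let $\theta<\mu$ be the least inaccessible with $\beta,\dot Q\in V_\theta$. A condition $m=(s,\dot e)\in\Prep_\mu*\dot E$ is \emph{upper} if $\min\dom s=\beta$ and $s(\beta)=(\dot Q,1)$. For $b=(s_0,\dot q)\in\LL$, let $b\cat m$ be obtained from $m$ by putting $s_0$ below $\beta$ and $(\dot Q,\dot q)$ at $\beta$. The part of a condition up to and including $\beta$ can be strengthened independently of the rest. Hence a generic filter containing an upper condition induces a generic filter on $\LL$. In particular, $G_\beta=G\cap\Prep_\beta$ is generic for $\Prep_\beta$ whenever $\beta$ is active in $G$.

\begin{lemma}\label{lemma_upper}
In this situation the following hold.
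\begin{enumerate}
\item Every descending sequence of fewer than $\theta$ upper conditions has a lower bound which is upper.
\item Given an upper $m$ and fewer than $\theta$ dense open subsets of $\Prep_\mu*\dot E$, there is an upper $m'\leq m$ such that $\{b\in\LL:b\cat m'\in D\}$ is dense in $\LL$ for each of these sets $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), all points above $\beta$ in the domains are at least $\theta$. So the union of the domains satisfies Definition \ref{definition_preparation}(1), and the iterands at these points, as well as $\dot E$, are forced to be $\theta$-closed. At each of these coordinates take a name for an element which is a lower bound of the given sequence if that sequence is descending. Induction on the coordinates shows that this gives a lower bound.

For (2), consider first a single $b\in\LL$ and a single $D$. Choose $m''=(s'',\dot e'')\in D$ below $b\cat m$, and let $b'\leq b$ be its part in $\LL$. Define an upper $m'$ with the same domain and iterands as $m''$ above $\beta$, as follows. Its entry at $\alpha>\beta$ names the entry of $m''$ if $s''\rs\alpha$ is in the generic filter, and otherwise names the entry of $m$, or $1$ if there is none. Its last entry is defined in the same way using $s''$. Then $m'\leq m$ and $b'\cat m'\leq m''$, so $b'\cat m'\in D$. Since $\LL$ has a dense subset of size less than $\theta$, we can use (1) to treat all pairs $(b,D)$ in turn.
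\end{proof}

\begin{corollary}\label{corollary_small_names}
Suppose $\mu$ is an inaccessible limit of inaccessibles.
\begin{enumerate}
\item If $G\subseteq\Prep_\mu$ is generic, then $\mu$ is inaccessible in $V[G]$, and $(V_\mu)^{V[G]}$ is the set $V_\mu[G]$ of values of names in $V_\mu$.
\item If $\dot E$ is forced to be a subset of $V_\mu[\dot G]$, then the conditions lying in $V_\mu$ are dense in $\Prep_\mu*\dot E$, and every upper condition has an upper extension in $V_\mu$.
\end{enumerate}
\end{corollary}

\begin{proof}
Given $\gamma<\mu$, by density some $\beta>\gamma$ is active with trivial iterand. By Lemma \ref{lemma_upper}(2), every $\gamma$-sequence of ordinals in $V[G]$ is then in $V[G_\beta]$, an extension by a poset of size less than $\mu$. This gives (1) and the first part of (2). Given an upper $(s,\dot e)$, apply Lemma \ref{lemma_upper}(2) in $\Prep_\mu$ to the set of conditions that force $\dot e$ to equal a name in $V_\mu$. Then mix the resulting names along a maximal antichain of $\LL$.
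\end{proof}

\subsection{Indiscernibles}\label{section_indiscernibles}

Our only use of the large cardinal hypothesis is the existence of good sets of indiscernibles (see \cite{Dodd} or \cite{Gitman}). This is usually stated for structures $L_\kappa[A]$; one takes $A$ to code $V_\kappa$ and the given relations.

\begin{fact}\label{fact_indiscernibles}
Suppose $\kappa$ is Ramsey and $\mathfrak A$ is an expansion of $(V_\kappa,\in)$ by countably many relations. There is a set $I\in[\kappa]^\kappa$ of inaccessible cardinals such that, for each $\beta\in I$, the set $I\setminus\beta$ is a set of order indiscernibles for $\mathfrak A$ with parameters from $V_\beta$.
\end{fact}

Fix such $\mathfrak A$ and $I$, where one of the relations of $\mathfrak A$ is a well-ordering $\lhd$ of $V_\kappa$. An increasing tuple from $I$ is \emph{above} $a$ if $a\in V_\beta$ for each of its entries $\beta$. Let $\D$ be the family of all relations $X$ on $V_\kappa$ for which there is a formula $\varphi$, without parameters, such that
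\[X(a)\iff\mathfrak A\models\varphi(a,\vec\beta)\]
whenever $\vec\beta$ is an increasing tuple from $I$ above $a$. A function is in $\D$ if its graph is.

\begin{lemma}\label{lemma_D}
The family $\D$ is countable and contains the relations of $\mathfrak A$. Furthermore,
\begin{enumerate}
\item $\D$ is closed under first-order definitions without parameters,
\item for $\beta\in I$, the set $V_\beta$ is an elementary substructure of $(V_\kappa,X)_{X\in\D}$,
\item for $X\in\D$, the truth value of $X(a,\vec\beta)$ is the same for all increasing $\vec\beta$ from $I$ above $a$, and the resulting relation of $a$ is in $\D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Closure under Boolean operations and (3) are immediate from indiscernibility. Suppose $X(a,a')$ is given by $\varphi$. By indiscernibility over $a$, the statement $\exists a'X(a,a')$ is equivalent to $(\exists a'\in V_\beta)\varphi(a,a',\vec\beta)$, for any increasing tuple $(\beta,\vec\beta)$ from $I$ above $a$. This gives closure under quantifiers, and (2) follows by the Tarski--Vaught criterion.
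\end{proof}

An \emph{$n$-configuration} is a triple $(\beta,h,\chi)$ where $\beta<\chi$ are in $I$ and $h\in[I\cap(\beta,\chi)]^n$. The next lemma lists, without repetitions, the ordinals below $\chi$ that can be defined from a configuration. Its proof is a form of the Erd\H{o}s--Rado canonization argument.

\begin{lemma}\label{lemma_coordinates}
There are functions $\iota_{n,j}\in\D$, for $n,j<\omega$, with the following properties.
\begin{enumerate}
\item For $\beta<\chi$ in $I$, the map $(v,j,\nu)\mapsto\iota_{|v|,j}(\nu,\beta,v,\chi)$ is an injection from $[I\cap(\beta,\chi)]^{<\omega}\times\omega\times\beta$ into $\chi$.
\item Suppose $\tau\in\D$, and $\tau(\nu,\beta,h,\chi)$ is an ordinal below $\chi$ for all $n$-configurations $(\beta,h,\chi)$ and all $\nu<\beta$. Then there is a $j^*<\omega$ such that each of these values equals $\iota_{|v|,j}(\nu',\beta,v,\chi)$ for some $v\subseteq h$, $j<j^*$ and $\nu'<\beta$.
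\end{enumerate}
\end{lemma}

\begin{proof}
An \emph{$n$-term} is a pair $(\tau,\nu)$ with $\tau$ as in (2) and $\nu<\kappa$. It has a value at every $n$-configuration with $\beta>\nu$. Two $n$-terms are \emph{equivalent} if they have the same value at some, and hence every, configuration where both are defined. A term \emph{ignores} $i<n$ if it has the same value at some, and hence every, pair of configurations that differ exactly in the $i^{th}$ element $h_i$ of $h$. It is \emph{reduced} if it ignores no $i$. For fixed functions, these properties of the ordinal parameters are in $\D$ by Lemma \ref{lemma_D}(3).

First we show that an ignored variable can be removed. Let $\zeta$ be the least ordinal, in the same gap of $(h\setminus\{h_i\})\cup\{\beta,\chi\}$ as $h_i$, such that replacing $h_i$ by $\zeta$ does not change $\tau(\nu,\beta,h,\chi)$. Suppose $(\tau,\nu)$ ignores $i$. Then $\zeta<h_i$ when the gap contains an element of $I$ below $h_i$, and so by indiscernibility $\zeta<h_i$ always. By Lemma \ref{lemma_D}(3), applied with $\zeta$ among the parameters, $\zeta$ is a function in $\D$ of $(\nu,\beta,h\cap h_i)$ alone. Substituting this function for $h_i$ gives a $\tau'\in\D$, depending only on $\tau$ and $i$, such that
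\[\tau(\nu,\beta,h,\chi)=\tau'(\nu,\beta,h\setminus\{h_i\},\chi)\]
whenever $(\tau,\nu)$ ignores $i$. For other $\nu$ let $\tau'$ be $0$. Repeating this, we obtain finitely many functions such that each value of $\tau$ at $(\nu,\beta,h,\chi)$ is the value at some $(\beta,v,\chi)$, with $v\subseteq h$, of a reduced term formed from one of these functions and $\nu$.

Next, suppose a reduced term at $(\beta,v,\chi)$ and a reduced term at $(\beta,v',\chi)$ have the same value. Then $v=v'$, and so the terms are equivalent. For otherwise we may assume that some $\alpha$ is in $v\setminus v'$. By indiscernibility we may spread out $v\cup v'\cup\{\chi\}$ and then move $\alpha$ alone, preserving the equality. The second value does not change, so the first term ignores a variable.

For each $n$, list the functions as in (2) as $\la\tau'_{n,j}:j<\omega\ra$. Define $\tau_{n,j}$ by recursion on $j$. At $2\nu$ it has the value of $\tau'_{n,j}$ at $\nu$. At $2\nu+1$ its value is the ordinal code of $(h,\rho,\nu)$ under G\"odel pairing, where $\rho<\beta^+$ is least such that no code of $(h,\rho,\nu')$ with $\nu'<\beta$ is of the form $\tau_{n,j'}(\nu'',\beta,h,\chi)$ with $j'<j$ and $\nu''<\beta$. Let $B_{n,j}$ be the set of $\nu$ such that $(\tau_{n,j},\nu)$ is reduced and is not equivalent to any $(\tau_{n,j'},\nu')$ with $(j',\nu')$ lexicographically below $(j,\nu)$. Then $B_{n,j}\in\D$, and the odd values ensure that $|B_{n,j}|=\kappa$.

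Let $\iota_{n,j}(\nu,\cdot)=\tau_{n,j}(\nu^*,\cdot)$, where $\nu^*$ is the $\nu^{th}$ element of $B_{n,j}$. By Lemma \ref{lemma_D}(2), for $\beta\in I$ we have $\nu<\beta$ if and only if $\nu^*<\beta$. For the same reason, the lexicographically least term equivalent to a term with parameter below $\beta$ also has parameter below $\beta$. Now (1) follows from the third paragraph and (2) from the second.
\end{proof}

\section{Restricting the iteration and limits of names}\label{section_restriction}

In this section $\kappa$ is Ramsey, $\Prep=\Prep_\kappa$, $\kappa\leq\xi<\kappa^+$ and $\lambda<\kappa$. We fix an $\Prep$-name $\dot\PP_\xi$ for a rule iteration of length $\xi$ and an $\Prep*\dot\PP_\xi$-name $\dot c$ for a function from $[\kappa]^{<\omega}$ to $\lambda$. The notation $V_\alpha$ always refers to the ground model.

In exact pairs we code each index $\eta<\xi$ by $b_{\kappa,\xi}^{-1}(\eta)$. Thus, if $G\subseteq\Prep$ is generic, the set $P$ of exact conditions of $\PP_\xi$ is a subset of $V_\kappa[G]$, and those of rank below $\beta$ involve only the stages in $F^\kappa_\xi(\beta)$. For nonempty $Z\subseteq V_\kappa$ let
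\[\MM(Z)=\{(s,\dot e)\in V_\kappa:s\Vdash_\Prep\dot e\in\dot\EE_\xi(Z)\}.\]
By Lemma \ref{lemma_density} and Corollary \ref{corollary_small_names}, this is dense in $\Prep*\dot\PP_\xi*\dot\BB(Z)$. By Remark \ref{remark_exact}(2) it is a complete suborder of $\MM=\MM(V_\kappa)$.

Let $\mathfrak A$ be the expansion of $(V_\kappa,\in,\lhd)$ by $\{\lambda\}$, the posets $\Prep$ and $\MM$, their forcing relations for atomic formulas about names in $V_\kappa$, and the relation $d\Vdash_\MM\dot c(a)=\zeta$. Let $I$, $\D$ and $\iota_{n,j}$ be as in Section \ref{section_indiscernibles}. Note that $\lambda<\min I$.

\begin{remark}\label{remark_definability}
Let $G^*$ denote the generic filter on $\MM$. Consider any first-order formula about $(V_\kappa[G^*],\in,G^*,X_1,\ldots,X_k)$, where $X_1,\ldots,X_k\in\D$. By the usual recursion on formulas and Lemma \ref{lemma_D}(1), the forcing relation for this formula is in $\D$. The same holds for $\Prep$ and the structure $(V_\kappa[G],\in,P)$.
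\end{remark}

\subsection{The restriction to an indiscernible}

Suppose $\beta\in I$. By elementarity $\beta$ is an inaccessible limit of inaccessibles, so Corollary \ref{corollary_small_names} applies to $\Prep_\beta$. The \emph{restriction of the iteration to $\beta$} is the set $P^\beta$ with $\Prep_\beta$-name
\[\{(\dot p,s)\in V_\beta:s\Vdash_\Prep\dot p\in\dot P\}.\]
For a nonempty set $Y$, define $\EE^\beta(Y)$ in $V[G_\beta]$ to be the poset of all exact pairs $(p,r)$ such that $p\in P^\beta$, $|r|<\beta$ and the copies of $r$ are in $Y$. Let $\LL^\beta(Y)=\Prep_\beta*\dot\EE^\beta(Y)$. The set $Y$ may be much larger than $\beta$.

\begin{lemma}\label{lemma_restriction}
Suppose $\beta\in I$.
\begin{enumerate}
\item If $\beta$ is active in $G$, then $P^\beta=P\cap V_\beta[G_\beta]$, and so $\EE^\beta(Y)\subseteq\EE_\xi(Y)$.
\item $\EE^\beta(Y)$ is forced to be $\beta$-closed.
\item $\LL^\beta(Y)$ has the $\beta^+$-chain condition, and it is a complete suborder of $\LL^\beta(Y')$ for $Y\subseteq Y'$.
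\item If $Z\subseteq V_\kappa$ and $\pi:Z\cap V_\beta\to Y$ is a bijection, then renaming the copies of $r$ by $\pi$ gives an order preserving map from $\MM(Z)\cap V_\beta$ onto a dense subset of $\LL^\beta(Y)$. We denote this map by $\pi$ as well.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a statement about $(V_\kappa[G],\in,P)$ involving names from $V_\beta$. By Lemma \ref{lemma_D}(2) and Remark \ref{remark_definability}, densely many $s\in\Prep_\beta$ decide it in $\Prep$, and if it is existential and decided positively, they force a name in $V_\beta$ to be a witness. So when $\beta$ is active in $G$ we have
\[(V_\beta[G_\beta],\in,P^\beta)\prec(V_\kappa[G],\in,P).\]
This gives (1). Every condition of $\Prep_\beta$ can be extended in $\Prep$ to make $\beta$ active, so we may assume that $\beta$ is active in proving the other clauses.

A descending sequence in $\EE^\beta(Y)$ of length less than $\beta$ uses fewer than $\beta$ copies. After renaming these, it belongs to $V_\beta[G_\beta]$. Thus (2) follows from Lemma \ref{lemma_closure} by elementarity.

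For (3), both $\Prep_\beta$ and $P^\beta$ have size at most $\beta$. Among $\beta^+$ exact pairs, the $\Delta$-system lemma gives two with the same $p$ whose second components agree on their common domain, and these are compatible. The second assertion is proved as in Remark \ref{remark_exact}(2), where $p$ was not changed.

In (4), the map is defined and order preserving by (1). Given a condition of $\LL^\beta(Y)$, undo the renaming in its second component. By Corollary \ref{corollary_small_names}(1) we can extend the first component to force the result to equal a name $\dot e\in V_\beta$, with copies in $Z\cap V_\alpha$ for some $\alpha<\beta$. Extend it again in $\Prep_\beta$ to decide in $\Prep$ whether $\dot e\in\dot\EE_\xi(Z\cap V_\alpha)$. By (1) the decision is positive, so we have a condition in $\MM(Z)\cap V_\beta$ whose image is below the given one.
\end{proof}

\subsection{Limits of tame names}

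\begin{definition}\label{definition_tame}
Let $S$ be $[n]^{<\omega}$ for some $n<\omega$, or $K(n)$ for some $1\leq n<\omega$. An $\MM(S\times\Omega)$-name $\dot f$ for a function from ${}^{<\omega}\kappa$ to $[\lambda]^{<\omega}$ is \emph{tame over $S$} if, for some $j$, it is an $\MM(S\times\Omega_j)$-name and the relation
\[\{(d,a,C):d\in\MM(S\times\Omega_j)\text{ and }d\Vdash\dot f(a)=C\}\]
is in $\D$.
\end{definition}

We identify names that are forced to be equal, so there are only countably many tame names. Suppose $J$ is a set of ordinals, $u\in[J]^n$ and $\dot f$ is tame over $[n]^{<\omega}$. Given a generic filter for $\MM([J]^{<\omega}\times\Omega)$, let $f_u$ be the value of $\dot f$ under the pullback of the filter along the increasing enumeration of $u$. We use the same notation for $K(n)$ and $K(J)$.

\begin{theorem}\label{theorem_limits}
To each $n$ and each tame $\dot f$ over $[n]^{<\omega}$ one can assign a tame $\dot f^*$ over $[n]^{<\omega}$ so that the following holds. For every $\gamma<\kappa$, the poset $\MM([\gamma]^{<\omega}\times\Omega)$ forces that there are unboundedly many $\beta<\kappa$ such that
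\begin{equation}\label{equation_limit}
f_u(a\cat\beta)=f^*_u(a)
\end{equation}
simultaneously for all $n$, all tame $\dot f$ over $[n]^{<\omega}$, all $u\in[\gamma]^n$ and all $a\in{}^{<\omega}\beta$.
\end{theorem}

\begin{proof}
Suppose $\beta<\chi$ are in $I$. We consider upper conditions of $\Prep*\dot\EE_\xi(V_\kappa)$ with respect to $\beta$ and the iterand $\dot\EE^\beta(\chi)$, which is allowed by Lemma \ref{lemma_restriction}(2). Thus $\LL=\LL^\beta(\chi)$, and the cardinal $\theta$ of Lemma \ref{lemma_upper} exceeds $\chi$. The filter added at stage $\beta$ is a directed subset of $\EE_\xi(V_\kappa)$ of size less than $\kappa$, by Lemma \ref{lemma_restriction}(1). Call an upper condition $(s,\dot e)$ a \emph{master condition} if $s$ forces $\dot e$ to be a lower bound of this filter. Master conditions exist by Lemma \ref{lemma_closure}, and their upper extensions are again master conditions.

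For any $h\subseteq(\beta,\chi)$ of order type $\gamma$, and $v\in[\gamma]^{<\omega}$, let $h[v]$ be the image of $v$ under the increasing enumeration of $h$. Define $\pi_h:[\gamma]^{<\omega}\times\Omega\to V_\kappa$ by
\[\pi_h(v,j,\nu)=\begin{cases}\iota_{|v|,j}(\nu,\beta,h[v],\chi)&\text{if }\nu<\beta,\\(h[v],j,\nu)&\text{if }\nu\geq\beta.\end{cases}\]
If $h\subseteq I$, then $\pi_h$ is injective by Lemma \ref{lemma_coordinates}(1), since the triples in the second case are not ordinals.

Enumerate the tame names as $\la\dot f^l:l<\omega\ra$. By recursion on $l$ we define $(\dot f^l)^*$ and a function $m_l\in\D$, such that for $\beta<\chi$ in $I$ the $m_l(\beta,\chi)$ form a descending sequence of master conditions in $\MM$.

Let $\dot f=\dot f^l$ be an $\MM([n]^{<\omega}\times\Omega_j)$-name as in Definition \ref{definition_tame}. Suppose $h\in[(\beta,\chi)]^n$, not necessarily contained in $I$, and $\pi_h$ is injective on $[n]^{<\omega}\times\Omega_j$. Let $\dot f^h$ be the $\MM$-name for the value of $\dot f$ under the pullback of the generic filter along $\pi_h$. There are at most $\chi$ names $\dot f^h(a\cat\beta)$ with $h$ of this kind and $a\in{}^{<\omega}\beta$. By Lemma \ref{lemma_upper}(2) and Corollary \ref{corollary_small_names}(2), there is a master condition $m\in\MM$, below $m_{l-1}(\beta,\chi)$ if $l>0$, such that each set
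\[D_{h,a}=\{b\in\LL:b\cat m\text{ decides }\dot f^h(a\cat\beta)\}\]
is dense open in $\LL$. Let $m_l(\beta,\chi)$ be the $\lhd$-least such $m$. This definition does not mention $I$, and it uses only finitely many of the functions $\iota_{n',j'}$. So, with a default value where the definition does not apply, $m_l\in\D$ by Remark \ref{remark_definability}.

Fix $h$. By the $\beta^+$-chain condition there is a nonempty $Y_0\subseteq\chi$ of size at most $\beta$ such that, for every $a\in{}^{<\omega}\beta$, the set $D_{h,a}\cap\LL^\beta(Y_0)$ contains a maximal antichain of $\LL$. Then $D_{h,a}\cap\LL^\beta(Y)$ is dense in $\LL^\beta(Y)$ whenever $Y_0\subseteq Y\subseteq\chi$. Let $\nu\mapsto\tau(\nu,\beta,h,\chi)$ be the $\lhd$-least function from $\beta$ onto such a set $Y_0$. Again $\tau\in\D$. Let $j^*\geq j$ be given by Lemma \ref{lemma_coordinates}(2), and put $Z=[n]^{<\omega}\times\Omega_{j^*}$. For every $n$-configuration $(\beta,h,\chi)$ we then have $Y_0\subseteq\pi_h[Z\cap V_\beta]$. By Lemma \ref{lemma_restriction}(4), for all $a\in{}^{<\omega}\beta$,
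\begin{equation}\label{equation_dense}
D_{h,a}\cap\pi_h[\MM(Z)\cap V_\beta]\ \text{ is dense in }\ \LL^\beta(\pi_h[Z\cap V_\beta]).
\end{equation}

We now assemble these decisions into a name at $\kappa$. For $d\in\MM(Z)$, $a\in{}^{<\omega}\kappa$ and $C\in[\lambda]^{<\omega}$, let $\Phi(d,a,C)$ hold if
\begin{equation}\label{equation_Phi}
\pi_h(d)\cat m_l(\beta,\chi)\Vdash\dot f^h(a\cat\beta)=C
\end{equation}
for some $n$-configuration $(\beta,h,\chi)$ with $d,a\in V_\beta$. As a relation of all its variables, \eqref{equation_Phi} is in $\D$. So by Lemma \ref{lemma_D}(3) the choice of configuration does not matter, and $\Phi\in\D$.

Fix $a$. If $\Phi(d,a,C)$ and $\Phi(d',a,C')$, where $d$ and $d'$ have a common extension, then $C=C'$, as we see by taking $\beta$ above that extension. Furthermore, the $d$ satisfying $\Phi(d,a,C)$ for some $C$ are predense in $\MM(Z)$. Indeed, given $d_0$, take a configuration above $d_0$ and $a$. By \eqref{equation_dense} there are $d\in\MM(Z)\cap V_\beta$ and $C$ with $\Phi(d,a,C)$ and $\pi_h(d)\leq\pi_h(d_0)$, and any extension of $d$ which makes $\beta$ active is below $d_0$. Hence there is an $\MM(Z)$-name $\dot f^*$ such that $\Phi(d,a,C)$ implies $d\Vdash\dot f^*(a)=C$. Its forcing relation is definable from $\Phi$, so it is tame. This completes the recursion.

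It remains to verify \eqref{equation_limit}. Let $d_0\in\MM([\gamma]^{<\omega}\times\Omega)$, and let $\beta\in I$ be arbitrarily large, with $d_0,\gamma\in V_\beta$. It suffices to find a generic filter containing $d_0$ for which $\beta$ is as required. Choose $\chi\in I$ and $H\subseteq I\cap(\beta,\chi)$ of order type $\gamma$. By Lemma \ref{lemma_upper}(1) and Corollary \ref{corollary_small_names}(2), there is a master condition $m\in\MM$ below all the $m_l(\beta,\chi)$. Let $G^*\subseteq\MM$ be generic with $\pi_H(d_0)\cat m\in G^*$. Let $L$ be the induced generic filter on $\LL$, and let $G'$ be the pullback of $G^*$ along $\pi_H$. Since $m$ is a master condition,
\begin{equation}\label{equation_master}
d\in\MM([\gamma]^{<\omega}\times\Omega)\cap V_\beta\ \text{ and }\ \pi_H(d)\in L\quad\text{imply}\quad d\in G'.
\end{equation}
In particular $d_0\in G'$.

Now fix $\dot f=\dot f^l$, with $n$, $Z$ and $\Phi$ as above, and fix $u\in[\gamma]^n$ and $a\in{}^{<\omega}\beta$. Let $h=H[u]$. The map $\pi_h$ is the composition of $\pi_H$ with the map induced by the enumeration of $u$. So $f_u$, computed from $G'$, is the value of $\dot f^h$ under $G^*$. By \eqref{equation_dense} and Lemma \ref{lemma_restriction}(3), there are $d\in\MM(Z)\cap V_\beta$ and $C$ satisfying \eqref{equation_Phi} with $\pi_h(d)\in L$. Then $\pi_h(d)\cat m_l(\beta,\chi)\in G^*$, so $f_u(a\cat\beta)=C$. By \eqref{equation_master}, $d$ is in the pullback of $G'$ along the enumeration of $u$. Since $\Phi(d,a,C)$ holds, we also have $f^*_u(a)=C$.
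\end{proof}

The copies in Theorem \ref{theorem_limits} that are indexed by the empty set are shared by all $u$. We now move them to a designated index $i$.

\begin{corollary}\label{corollary_limits}
To all $p<n<\omega$ and each tame $\dot f$ over $K(n)$ one can assign a tame $\Lim_p\dot f$ over $K(n)$ so that the following holds. For all $i<\gamma<\kappa$, the poset $\MM(K(\gamma)\times\Omega)$ forces that there are unboundedly many $\beta<\kappa$ such that
\[f_u(a\cat\beta)=(\Lim_pf)_u(a)\]
whenever $\dot f$ is tame over $K(n)$, $u\in[\gamma]^n$ has $i$ as its $p^{th}$ element, and $a\in{}^{<\omega}\beta$.
\end{corollary}

\begin{proof}
For $k\in K(\gamma)$ let $v=\ran k\setminus\{i\}$. Let $\bar k$ be obtained from $k$ by replacing $i$ with $0$ and the elements of $v$, in increasing order, with $1,\ldots,|v|$. For fixed $v$, the possible $\bar k$ form a countably infinite set depending only on $|v|$. Let $\#\bar k$ be the position of $\bar k$ in this set, ordered first by length and then lexicographically. Then
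\[(k,j,\nu)\mapsto(v,\,j,\,\omega\cdot\nu+\#\bar k)\]
is a bijection from $K(\gamma)\times\Omega$ onto $[\gamma\setminus\{i\}]^{<\omega}\times\Omega$ which preserves $j$. If $i$ is the $p^{th}$ element of $u\in[\gamma]^n$, then its restriction to $K(u)\times\Omega$ is, up to the increasing enumeration of $u$, the corresponding bijection for $(n,p)$ in place of $(\gamma,i)$. The latter bijection is definable, so it turns $\dot f$ into a tame name over $[n-1]^{<\omega}$. Apply the operation of Theorem \ref{theorem_limits} to this name and transfer the result back to obtain $\Lim_p\dot f$. The conclusion is Theorem \ref{theorem_limits} for the order type of $\gamma\setminus\{i\}$.
\end{proof}

\section{Homogeneous sets and the consistency results}\label{section_consistency}

We keep the assumptions of Section \ref{section_restriction} until Section \ref{section_final}. Let $W$ be a generic extension of $V$ by $\Prep*\dot\PP_\xi$, and let $c\in W$ be the value of $\dot c$.

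For a nonempty $A\in W$ of size less than $\kappa$, a \emph{generic over $A$} is a $W$-generic $g$ for $\BB(K(A)\times\Omega)$. A condition of this poset is the same thing as a function $\sigma:K(A)\to\BB(\Omega)$. For nonempty $u\subseteq A$ we write $g|u$ and $\sigma|u$ for the parts indexed by $K(u)$. A generic over an ordinal $\gamma$, together with the filter that gave $W$, determines a generic filter for $\MM(K(\gamma)\times\Omega)$. So tame names can be evaluated at it.

\subsection{Forking generic branches}

When all the top nodes of a stump are split, the set $A$ of top nodes is replaced by $A\times2$. Each member of $K(A\times2)$ is obtained by pairing the entries of some $k\in K(A)$ with those of some $\varepsilon\in{}^{|k|}2$; we write it as $k*\varepsilon$. We turn a generic over $A$ into a generic over $A\times2$ by restricting it to a level below $\kappa$ and continuing the restriction in several independent ways.

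\begin{definition}\label{definition_fork}
Suppose $g$ is generic over $A$ and $\vec\beta=\la\beta_i:i\in A\ra$ is a sequence of ordinals below $\kappa$. For a coordinate $(\eta,y,(k,j,\nu))$, let $\beta=\beta_{k(0)}$ and
\[\hat y=\begin{cases}g(\eta,y,(k,j,\nu))\rs\beta&\text{if }\eta\in F^\kappa_\xi(\beta)\text{ and }|y|,\nu<\beta,\\ y&\text{otherwise.}\end{cases}\]
The \emph{fork of $g$ at $\vec\beta$} is the function $g^{\vec\beta}$ given by
\[g^{\vec\beta}(\eta,y,(k*\varepsilon,j,\nu))=g(\eta,\hat y,(k,j,\ulcorner|y|,\varepsilon,\nu\urcorner)),\]
where the corners denote a fixed definable injective coding by ordinals below $\kappa$.
\end{definition}

\begin{lemma}\label{lemma_fork}
Suppose $g$ is generic over $A$ and $\vec\beta\in W[g]$.
\begin{enumerate}
\item $g^{\vec\beta}$ is generic over $A\times2$.
\item Forking commutes with bijections of $A$, and $g^{\vec\beta}|(u\times2)=(g|u)^{\vec\beta\rs u}$ for nonempty $u\subseteq A$. The part of $g^{\vec\beta}$ indexed by $\Omega_j$ depends only on the part of $g$ indexed by $\Omega_j$.
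\item If $\sigma\in g$ and all $\beta_i$ are sufficiently large, then $g^{\vec\beta}$ contains the condition $\sigma^*$ given by $\sigma^*(k*\varepsilon)=\sigma(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\hat y\neq y$ for fewer than $\kappa$ coordinates, so by Lemma \ref{lemma_density}(4) the assignment of the nodes $\hat y$ is in $W$. Hence the map
\[(\eta,y,(k*\varepsilon,j,\nu))\mapsto(\eta,\hat y,(k,j,\ulcorner|y|,\varepsilon,\nu\urcorner))\]
is in $W$. It is injective because $y=\hat y\rs|y|$. Therefore $g^{\vec\beta}$ is $W$-generic for the product, with supports of size less than $\kappa$, of the cones above the nodes $\hat y$. A dense subset of this product is the part of $\BB(K(A\times2)\times\Omega)$ below the condition that has value $\hat y$ wherever $\hat y\neq y$. This proves (1). Clause (2) is clear from the definition. For (3), if $\beta$ is large enough then every coordinate of $\sigma$ falls under the first case in the definition of $\hat y$, and $\hat y$ extends the value of $\sigma$ there.
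\end{proof}

\subsection{A rule for a coloring}

For $l<\omega$, a generic $g$ over a finite set and $a\in[\kappa]^{<\omega}$, we define a finite set $\Gamma_l(g,a)\subseteq\lambda$. One should think of it as the set of colors that can be reached from $a$ after $l$ more forks. We ensure that $\Gamma_l$ is invariant under bijections of the finite set, and that for each $n\geq1$ the function $a\mapsto\Gamma_l(g,\ran a)$ on ${}^{<\omega}\kappa$, for $g$ generic over $n$, is given by a tame name over $K(n)$. The definition is uniform in $W$, so it is really a recursion on names in $V$.

Let $\Gamma_0(g,a)=\{c(a)\}$. Given $\Gamma_l$, for $g$ generic over $n$ and $\vec\beta\in{}^n\kappa$ let
\[\Delta_l(g,a,\vec\beta)=\bigcup\{\Gamma_l(g^{\vec\beta}|w,\,a\cup a'):\emptyset\neq w\subseteq n\times2\text{ and }a'\subseteq\ran\vec\beta\}.\]
Only finitely many tame names are evaluated here. By Lemma \ref{lemma_fork}(2), for some $j$ the function $\Delta_l$ is first-order definable from their forcing relations and from the generic filter on $\MM(K(n)\times\Omega_j)$. By Remark \ref{remark_definability}, there is thus a tame name $\dot f_n$ over $K(n)$ with $f_n(a\cat\vec\beta)=\Delta_l(g,\ran a,\vec\beta)$. Let $\dot f_p=\Lim_p\dot f_{p+1}$ for $p<n$, and let $\Delta^*_l(g,a)$ be the value of $f_0$ at the increasing enumeration of $a$. Finally, if $g$ is generic over a set $u$ of size $n$, let
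\[\Gamma_{l+1}(g,a)=\bigcup_{g'}\Delta^*_l(g',a),\]
where $g'$ ranges over the $n!$ generics over $n$ obtained from $g$ by bijections between $u$ and $n$. This is again invariant and tame.

Every value of $\Delta^*_l$ is a value of $\Delta_l$, by Corollary \ref{corollary_limits} with $\gamma=n$. So $|\Gamma_l(g,a)|\leq M(l,n)$ for generics over sets of size at most $n$, where
\[M(0,n)=1\quad\text{and}\quad M(l+1,n)=n!\cdot8^n\cdot M(l,2n).\]
We let $N_n=\sum_{l\leq2n}M(l,1)$.

\begin{theorem}\label{theorem_rule}
In $W$ there are a rule $\R$ over $\la T^\eta:\eta<\xi\ra$ and sets $C^n\subseteq\lambda$ with $|C^n|\leq N_n$, such that $c"[\ran x]^n\subseteq C^n$ for all $(t,\ell,x)\in\R$ and $n<\omega$.
\end{theorem}

\begin{proof}
Work in $W$. By distributivity there is a condition $\sigma_0\in\BB(K(\{\emptyset\})\times\Omega)$ which decides $\Gamma_l(\dot g,\emptyset)$ for every $l$. Let $C_n$ be the union of the decided values for $l<n$. These sets increase with $n$. Put $C^n=C_{2n+1}$, so that $|C^n|\leq N_n$.

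Let $\R$ be the set of labelled stumps $(t,\ell,x)$, of any height $\delta$, such that for all $\gamma\leq\delta$, all nonempty finite $u\subseteq t_\gamma$, all finite $a\subseteq x[\gamma]$ and all $l<\omega$,
\begin{equation}\label{equation_rule}
\ell\rs K(u)\ \Vdash_{\BB(K(u)\times\Omega)}\ \Gamma_l(\dot g,a)\subseteq C_{l+2|a|+|u|}.
\end{equation}
Taking $l=0$ and $|u|=1$ shows that $c"[\ran x]^n\subseteq C^n$. We must check that $\R$ is a rule.

The stump of height $0$ labelled by $\sigma_0$ is in $\R$, and the rest of (R1) and (R3) is clear. For (R4), suppose $\delta$ is a limit, and $u\subseteq t_\delta$ and $a\subseteq x[\delta]$ are finite. Choose $\gamma<\delta$ such that $a\subseteq x[\gamma]$ and restriction to $\gamma$ is a bijection from $u$ onto a set $u'\subseteq t_\gamma$. Under this bijection $\ell\rs K(u)$ is stronger than $\ell\rs K(u')$. So \eqref{equation_rule} for $u$ follows from \eqref{equation_rule} for $u'$ and the invariance of $\Gamma_l$.

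For (R2), let $(t,\ell,x)\in\R$ have height $\delta$ and let $\sigma=\ell\rs K(t_\delta)$. Identify $t_\delta$ with an ordinal $\gamma<\kappa$, and the next level of the stump with $\gamma\times2$. Let $g$ be generic over $\gamma$ with $\sigma\in g$. In $W[g]$, where $\kappa$ is still regular, choose an increasing sequence $\vec\beta=\la\beta_i:i<\gamma\ra$ such that $\beta_i$ is as in Corollary \ref{corollary_limits} for $i$. Take $\beta_0$ above $\ran x$ and large enough for Lemma \ref{lemma_fork}(3).

Suppose $u=\{i_0<\cdots<i_{n-1}\}\subseteq\gamma$ is nonempty, $a\subseteq\ran x$ is finite and $l<\omega$. Identify $u$ with $n$ and $a$ with its increasing enumeration. For the names $\dot f_p$ used to define $\Delta^*_l$, the choice of $\beta_{i_p}$ gives
\[(f_{p+1})_u(a\cat\la\beta_{i_0},\ldots,\beta_{i_p}\ra)=(f_p)_u(a\cat\la\beta_{i_0},\ldots,\beta_{i_{p-1}}\ra)\]
for each $p<n$. Combining these equalities with \eqref{equation_rule}, we obtain
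\begin{equation}\label{equation_step}
\Delta_l(g|u,a,\vec\beta\rs u)=\Delta^*_l(g|u,a)\subseteq\Gamma_{l+1}(g|u,a)\subseteq C_{l+1+2|a|+|u|}.
\end{equation}

We claim that for all $l<\omega$, all nonempty finite $w\subseteq\gamma\times2$ and all finite $a'\subseteq\ran x\cup\{\beta_0\}$,
\begin{equation}\label{equation_claim}
\Gamma_l(g^{\vec\beta}|w,a')\subseteq C_{l+2|a'|+|w|}.
\end{equation}
Let $u_0\subseteq\gamma$ be the projection of $w$, and let $a=a'\setminus\{\beta_0\}$. There are three cases.
\begin{enumerate}[(i)]
\item Suppose $\beta_0\notin a'$ and $|u_0|=|w|$. By Lemma \ref{lemma_fork}(3), $g^{\vec\beta}|w$ contains the copy of $\sigma|u_0$ under the projection. So \eqref{equation_claim} follows from \eqref{equation_rule}.
\item Suppose $\beta_0\notin a'$ and $|u_0|<|w|$. Let $u=u_0$.
\item Suppose $\beta_0\in a'$. Let $u=u_0\cup\{0\}$, so that $|u|\leq|w|+1$ and $|a|=|a'|-1$.
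\end{enumerate}
In cases (ii) and (iii) we have $1+2|a|+|u|\leq2|a'|+|w|$. Moreover, by Lemma \ref{lemma_fork}(2), the left side of \eqref{equation_claim} is contained in $\Delta_l(g|u,a,\vec\beta\rs u)$. So \eqref{equation_claim} follows from \eqref{equation_step}.

By Lemma \ref{lemma_fork}(1), each instance of \eqref{equation_claim} is forced over $W$ by a condition in $g^{\vec\beta}|w$. There are fewer than $\kappa$ instances. Let $\sigma'$ be the pointwise union of these conditions and of $\sigma^*$. Its values are proper initial segments of cofinal branches, and it is in $W$ by distributivity. So it is a condition. Label the new level by $\sigma'$ and put $x(\delta)=\beta_0$. The result belongs to $W$, end extends $(t,\ell,x)$ and satisfies \eqref{equation_rule}.
\end{proof}

\subsection{Proofs of the main theorems}\label{section_final}

\begin{proof}[Proof of Theorem \ref{theorem_main}]
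Adding a Cohen subset of $\kappa^+$ adds no subsets of $\kappa$, so we may assume that $2^\kappa=\kappa^+$. Let $G\subseteq\Prep_\kappa$ be generic. By Corollary \ref{corollary_small_names}, $\kappa$ is inaccessible in $V[G]$. Since $|\Prep_\kappa|=\kappa$, the cardinal $\kappa^+$ is preserved and $2^\kappa=\kappa^+$ still holds.

In $V[G]$ we construct a rule iteration $\PP_{\kappa^+}$. At stages below $\kappa$ we use the trivial rule. At a stage $\xi\geq\kappa$, a bookkeeping function provides a $\lambda<\kappa$ and a $\PP_\xi$-name $\dot c$ for a function from $[\kappa]^{<\omega}$ to $\lambda$. The names fixed in Section \ref{section_restriction} were arbitrary, so $\PP_\xi$ forces that there is a rule for $\dot c$ as in Theorem \ref{theorem_rule}. We let $\dot\R_\xi$ name such a rule. By Lemma \ref{lemma_density}(5), every such coloring in the final extension has a name at some stage below $\kappa^+$, and each stage has at most $\kappa^+$ nice names for colorings. So the bookkeeping can be arranged to treat all of them.

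Consider the extension of $V[G]$ by $\PP_{\kappa^+}$. Clause (1) holds by Proposition \ref{proposition_aronszajn}. Suppose the coloring $c$ was treated at stage $\xi$. Let $X$ be the union of the sets $\ran x$ for $(t,\ell,x)$ in the generic filter at that stage. By Lemma \ref{lemma_density}(3) we have $|X|=\kappa$, and by Theorem \ref{theorem_rule} we have $|c"[X]^n|\leq N_n$ for all $n$. This is clause (2), and it implies that $\kappa$ is Rowbottom.

To see that $\kappa$ is J\'onsson, given $c:[\kappa]^{<\omega}\to\kappa$, apply (2) to $a\mapsto\min(c(a),\omega_1)$. On the resulting set, $c$ omits some countable ordinal.
\end{proof}

For Theorem \ref{theorem_least} we use the following facts about the Dodd--Jensen core model $K$. The first part is in \cite{Dodd}, and the second is a special case of the main theorem of \cite{Mitchell}.

\begin{fact}\label{fact_core}
Suppose there is no inner model with a measurable cardinal.
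\begin{enumerate}
\item Every set forcing extension of $K$ has core model $K$ and has no inner model with a measurable cardinal.
\item Every J\'onsson cardinal is Ramsey in $K$.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem \ref{theorem_least}]
If there is a J\'onsson cardinal, then either there is an inner model with a measurable cardinal or Fact \ref{fact_core}(2) applies. In both cases there is an inner model with a Ramsey cardinal.

Conversely, suppose there is a Ramsey cardinal. We may assume that there is no inner model with a measurable cardinal. For if there is one, then there are transitive set models of ZFC with a Ramsey cardinal, and we can work in one of least height. By Fact \ref{fact_core}(2), $K$ has a Ramsey cardinal. Let $\kappa$ be the least one, and apply Theorem \ref{theorem_main} over $K$. In the extension, $\kappa$ is inaccessible, Rowbottom and J\'onsson, and is not weakly compact. By Fact \ref{fact_core}, every J\'onsson cardinal of the extension is Ramsey in $K$, and hence is at least $\kappa$.
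\end{proof}

\begin{thebibliography}{99}

\bibitem{BenhamouZhang} T. Benhamou and J. Zhang, \emph{Transferring compactness}, arXiv:2307.06910.

\bibitem{Cody} B. Cody, \emph{Higher indescribability and derived topologies}, J. Math. Log. \textbf{24} (2024), Paper No. 2350001.

\bibitem{CodyHoly} B. Cody and P. Holy, \emph{Ideal operators and higher indescribability}, arXiv:2105.01776.

\bibitem{DevlinJohnsbraten} K. Devlin and H. Johnsbr{\aa}ten, \emph{The Souslin problem}, Lecture Notes in Mathematics 405, Springer, 1974.

\bibitem{DobrinenHathaway} N. Dobrinen and D. Hathaway, \emph{The Halpern--L\"auchli theorem at a measurable cardinal}, J. Symb. Log. \textbf{82} (2017); arXiv:1608.00592.

\bibitem{Dodd} A. Dodd, \emph{The core model}, London Mathematical Society Lecture Note Series 61, Cambridge University Press, 1982.

\bibitem{DLM} M. D\v{z}amonja, J. Larson and W. Mitchell, \emph{A partition theorem for a large dense linear order}, Israel J. Math. \textbf{171} (2009), 237--284.

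\bibitem{GartiShelah} S. Garti and S. Shelah, \emph{Double weakness}, arXiv:2002.03573.

\bibitem{Gitman} V. Gitman, \emph{Ramsey-like cardinals}, J. Symb. Log. \textbf{76} (2011), 519--540.

\bibitem{Hamkins} J. D. Hamkins, \emph{The lottery preparation}, Ann. Pure Appl. Logic \textbf{101} (2000), 103--146.

\bibitem{Kanamori} A. Kanamori, \emph{The higher infinite}, second edition, Springer, 2003.

\bibitem{Kunen70} K. Kunen, \emph{Some applications of iterated ultrapowers in set theory}, Ann. Math. Logic \textbf{1} (1970), 179--227.

\bibitem{Kunen78} K. Kunen, \emph{Saturated ideals}, J. Symb. Log. \textbf{43} (1978), 65--76.

\bibitem{Mitchell} W. Mitchell, \emph{J\'onsson cardinals, Erd\H{o}s cardinals, and the core model}, J. Symb. Log. \textbf{64} (1999), 1065--1086.

\bibitem{Rinot} A. Rinot, \emph{Chain conditions of products, and weakly compact cardinals}, Bull. Symb. Log. \textbf{20} (2014), 293--314.

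\bibitem{Shelah288} S. Shelah, \emph{Strong partition relations below the power set: consistency; was Sierpi\'nski right? II}, in Sets, graphs and numbers, Colloq. Math. Soc. J\'anos Bolyai 60, North-Holland, 1992, 637--668.

\bibitem{Shelah413} S. Shelah, \emph{More J\'onsson algebras}, Arch. Math. Logic \textbf{42} (2003), 1--44; arXiv:math/9809199.

\bibitem{Tryba} J. Tryba, \emph{On J\'onsson cardinals with uncountable cofinality}, Israel J. Math. \textbf{49} (1984), 315--324.

\bibitem{Zhang} J. Zhang, \emph{A tail cone version of the Halpern--L\"auchli theorem at a large cardinal}, J. Symb. Log. \textbf{84} (2019); arXiv:1704.06827.

\end{thebibliography}

\end{document}
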